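# Stark's conjecture for ring class characters of CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Stark's conjecture for every ring class character of every CM field. For a CM field of degree $2d$, the $L$-function of a nontrivial such character vanishes to order $d$ at $s=0$. The proof transfers Viazovska's see-saw and embedding argument to the coherent cohomology of Hilbert modular varieties.

## 1. Introduction

Let $F$ be a totally real field of degree $d$ and $E/F$ a CM extension, with quadratic character $\varepsilon$. A *ring class character* is a finite order Hecke character $\chi$ of $E$ that is trivial on the ideles of $F$. It cuts out a field $H$ that is dihedral over $F$. If $\chi\ne1$, then $L(s,\chi)=L(s,\chi^{-1})$ vanishes to order $d$ at $s=0$. Write $L^*(0,\chi)$ for its leading coefficient.

Consider the $\chi$-eigenspaces
$$U(\chi)=(\mathcal O_H^\times\otimes\overline{\mathbb Q})^\chi\ \subset\ M(\chi)=(H^\times\otimes\overline{\mathbb Q})^\chi .$$
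The first has dimension $d$. Extend the real embeddings of $F$ to $\iota_1,\dots,\iota_d:\overline F\to\mathbb C$, and put $\log_j(u\otimes\beta)=\beta\log|\iota_ju|$.

The group $\mathrm{Aut}(\mathbb C)$ acts on the coefficients $\overline{\mathbb Q}\subset\mathbb C$, and on every complex vector space with a $\mathbb Q$-structure. Call a family $x_\chi$, indexed by a Galois orbit of characters, *equivariant* if $\sigma(x_\chi)=x_{\sigma\chi}$ for all $\sigma\in\mathrm{Aut}(\mathbb C)$. Choose equivariant bases $u_1,\dots,u_d$ of the spaces $U(\chi)$ and set $R(\chi)=\det(\log_ju_i)$.

**Theorem A.** *For every CM field $E$ and every ring class character $\chi\neq1$,*
$$\sigma\!\left(\frac{R(\chi)}{L^*(0,\chi)}\right)=\frac{R(\sigma\chi)}{L^*(0,\sigma\chi)}\qquad\text{for all }\sigma\in\mathrm{Aut}(\mathbb C).$$
*In particular $L^*(0,\chi)\in\mathbb Q(\chi)^\times R(\chi)$.*

This is Stark's conjecture for $\chi$ in Tate's formulation [Ta, I.5.1]. The conjecture is invariant under induction, so it follows for:

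- every totally odd two-dimensional Artin representation with dihedral image, over any totally real field;
- the adjoint of every CM Hilbert newform of parallel weight one.

We do not address integral refinements.

### Previous results

Stark's conjecture is classical for rational-valued characters, for order of vanishing zero, and for abelian characters of $\mathbb Q$ and of imaginary quadratic fields [St, Ta]. This gives Theorem A when $d=1$ or when $\chi$ has order $2$, $3$, $4$ or $6$.

In 2026, Radchenko and Wheeler [RW] proved the algebraicity of the rank one Stark units over real quadratic fields; see the introduction of [Zh] for the sequel. R. Zhang [Zh] treated cyclotomic extensions of complex cubic fields in ranks one and two.

To my knowledge, all previously known cases of rank at least two reduce by Artin formalism to rational characters and to rank at most one. Theorem A was open already for a class group character of order $5$ of a general quartic CM field.

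### Method

Viazovska [V1] evaluates integrals against binary theta series by adding a definite lattice, following Borcherds [Bo, §8]. By a see-saw identity, the theta kernel of the larger space restricts to the original kernel times a holomorphic theta series. One proves algebraicity on the larger Shimura variety and divides that factor out. For $F=\mathbb Q$ this is closely tied to the arithmetic of weight one mock modular forms [V2, DL, Eh]. Y. Li [Li] developed a version over totally real fields for differences of CM points, and §3 uses his idea of taking differences.

We use several holomorphic theta series with no common zero, so that the division can be carried out in coherent cohomology. We do this twice.

1. Embedding a binary space in a ternary one shows that the periods of a weight one CM form in $H^1$ are logarithms of units (§3).
2. Embedding $(M_2(F),\det)$ in large spaces shows that a Shimizu theta kernel is a rational cohomology class (§4). This class acts as the coproduct of an exterior algebra (§5).

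So the period in $H^d$, which is essentially $L(1,\chi)$, is the determinant of the periods in $H^1$. Such a structure was predicted by Horawa [Ho], following Prasanna, Harris and Venkatesh.

## 2. Preliminaries

From now on $d\ge2$ and $\chi^2\ne1$. Write $\mathbb A$ and $\mathbb A_E$ for the *finite* adeles of $F$ and $E$. Put $\mathrm{Nm}=N_{E/F}$, with kernel $\mathbb A_E^1$ in $\mathbb A_E^\times$, and let $\mathbf N$ be the absolute norm. For $t\in F^\times$ put $\operatorname{sgn}t=\{j:t_j<0\}$.

For $\tau\in\mathbb H^d$ let $v=\operatorname{Im}\tau$, and let $\tau^I$ be obtained by conjugating the coordinates in $I\subset\{1,\dots,d\}$. With $e(x)=e^{2\pi ix}$, put
$$q_I^t=e\Big(\sum_j t_j\tau^I_j\Big),\qquad q^t=q^t_\emptyset,\qquad \eta_j=\bar\partial\log v_j,\qquad \eta_I=\bigwedge_{j\in I}\eta_j .$$
For a function $a$ on $F^\times$ put
$$\alpha_I(a)=\sum_{\operatorname{sgn}t=I}a(t)\,q_I^t\,\eta_I .$$

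### Coherent cohomology

Let $X$ be a neat arithmetic quotient of a Hermitian domain, and $\overline X$ a smooth projective toroidal compactification with boundary $\partial$. Automorphic bundles $\mathcal E$ are extended canonically to $\overline X$. We use three standard facts.

- **(F1)** Slowly increasing $(0,*)$-forms compute $H^*(\overline X,\mathcal E)$, and rapidly decreasing ones compute $H^*(\overline X,\mathcal E(-\partial))$. Both come from fine resolutions, and Serre duality is given by integration [Ha].
- **(F2)** Shimura varieties, automorphic bundles and toroidal compactifications have functorial canonical models over the reflex field [Mi, Pi].
- **(F3)** If the boundary of the minimal compactification has codimension $c$, then $H^i(\overline X,\mathcal E)\to H^i(X^{\rm an},\mathcal E)$ is injective for $i<c-1$ [La, §4.2].

Let $Y=\Gamma\backslash\mathbb H^d$, where $\Gamma\subset\mathrm{SL}_2(\mathcal O_F)$ is a principal congruence subgroup of rational integer level, shrunk as needed. Let $\omega$ be the bundle of parallel weight one.

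We use the $\mathbb Q$-structure in which the rational modular forms are those with rational $q$-expansion [Sh]. It is the canonical model for the group of $g\in\mathrm{GL}_2(F)$ with rational determinant. The level is generated by the principal congruence subgroup and the matrices $\delta_u=\mathrm{diag}(u,1)$, $u\in\widehat{\mathbb Z}^\times$. (The opposite convention gives $\mathrm{diag}(1,u)$ and changes nothing below.)

Put $\mathsf H^k=\varinjlim_\Gamma H^k(\overline Y,\omega)$. The action of $\mathrm{SL}_2(F)$ preserves $\mathsf H^k_{\overline{\mathbb Q}}$.

Let $\mathsf S^k$ be the space of cuspidal harmonic $(0,k)$-forms with values in $\omega$. The residual spectrum consists of constants, so $\mathsf S^k$ maps isomorphically onto the image of $H^k(\omega(-\partial))\to\mathsf H^k$ [Ha, §5]. The kernel of this last map comes from the boundary, so its Hecke eigenvalues are Eisenstein. Hence $\mathsf S^k$ is a $\mathbb Q$-rational subspace of both groups. Serre duality pairs $\mathsf S^0$ and $\mathsf S^d$ perfectly.

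**Lemma 1.** *Each $\log_j$ is injective on $M(\chi)$.*

*Proof.* Write $u=\sum u_i\otimes\beta_i$ with the $\beta_i$ linearly independent over $\mathbb Q$. If $\log_ju=0$, Baker's theorem gives $|\iota_ju_i|=1$ for all $i$. So complex conjugation at $\iota_j$ sends $u$ to $-u$. It also sends $M(\chi)$ to $M(\chi^{-1})$. Since $\chi^2\neq1$, we get $u=0$. ∎

**Lemma 2.** *Let $\beta\in F$ be totally positive, $\mathfrak p$ a prime, and $\Omega\subset F_{\mathfrak p}$ a ball around $0$. There are finitely many rational-valued Schwartz functions $\varphi'_a$ on $\mathbb A$, supported where $x_{\mathfrak p}\in\Omega$, such that the series*
$$\vartheta_a=\sum_{x\in F}\varphi_a'(x)q^{\beta x^2}$$
*have no common zero on the minimal compactification of $Y$, and hence none on $\overline Y$.*

*Proof.* The inverse limit of the minimal compactifications is compact. So it suffices to find a series that is nonzero at one given point $(\tau,g)$, where $\tau\in\mathbb H^d\cup\{\infty\}$ and $g\in\mathrm{SL}_2(\mathbb A)$. The value there is the value at $\tau$ of the theta series of $g\varphi'$, for the Weil representation.

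The functional $\varphi'_{\mathfrak p}\mapsto(g_{\mathfrak p}\varphi'_{\mathfrak p})(0)$ is a nonzero multiple either of evaluation at $0$ or of integration against a function of modulus one. Choose $\varphi'_{\mathfrak p}$ supported in $\Omega$ and outside its kernel. Away from $\mathfrak p$, let $g\varphi'$ be the characteristic function of $n\widehat{\mathcal O}_F^{\mathfrak p}$.

As $n$ becomes more divisible, the value tends to the nonzero term $x=0$. Rational-valued functions span the Schwartz space, so one of them works. ∎

## 3. Periods in degree one

Fix a prime $\mathfrak l$ of $F$ inert in $E$. Let $\varpi\in\mathbb A^\times$ be a uniformizer at $\mathfrak l$ and $1$ elsewhere. Give $\mathbb A_E$ the quadratic form $Q=\varpi\,\mathrm{Nm}$.

Since $\varepsilon(\varpi)=-1$, for each $j$ there is $e_j\in\mathbb A_E^\times$ with $Q(e_j)\in F^\times$ of sign $\{j\}$. It is unique up to $E^\times\mathbb A_E^1$. For a Schwartz function $\varphi$ on $\mathbb A_E$ put
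$$\theta_j(\varphi)=\int\chi(h)^{-1}\sum_{w\in e_jE}\varphi(w\bar h/h)\,q_{\{j\}}^{Q(w)}\,\eta_j\,dh .$$
Here and below, $dh$ is the probability Haar measure on $E^\times\mathbb A^\times\backslash\mathbb A_E^\times$. Since $\chi\ne1$, this theta series lies in $\mathsf S^1$. Changing $e_j$ multiplies it by a value of $\chi$.

**Theorem 3.** *Let $\varphi$ be rational-valued with $\varphi(0)=0$. For suitable $e_j$, the same for all conjugates of $\chi$, there is an equivariant $c\in\mathsf H^1_{\overline{\mathbb Q}}\otimes U(\chi)$ such that $\log_jc=\theta_j(\varphi)$ for every $j$.*

### 3.1. A Shimura curve

Write $E=F(\mathbf i)$ with $\mathbf i^2\in F$, and choose a totally positive $\rho\in F$. Let $\mathbb B=\mathbb A_E\oplus\mathbb A_E\mathbf j$ be the quaternion algebra with $\mathbf j^2=-\varpi/\rho$. Its trace zero part
$$\mathbb V=\mathbb A\mathbf i\oplus\mathbb A_E\mathbf j,\qquad Q=\rho\,\mathrm{Nrd},$$
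is the orthogonal sum of a line and our binary space.

The product of the local invariants of $\mathbb B$ is $(-1)^{d-1}$. So for each $j$ we have $\mathbb B\cong B_j\otimes\mathbb A$, where $B_j/F$ is split at the $j$-th real place and ramified at the others.

Put $G=\mathbb B^\times/\mathbb A^\times$. By [YZZ2, §3.1] there is a tower of projective curves $X_K$ over $F$, with an $F$-rational action of $G$, such that
$$X_K(\mathbb C)=B_j^\times\backslash\mathbb H^\pm\times G/K\qquad\text{via }\iota_j .$$
The tower has a point $P$ fixed by $E^\times$. It is defined over $E^{\rm ab}$, and with a suitable normalization of the reciprocity map, the Artin symbol of $h$ sends $P$ to $Ph$. We choose the identifications so that $\iota_jP=[z_j,1]$, and take $K$ sufficiently small.

Suppose $x\in\mathbb V$ and $Q(x)\in F$ is totally positive. Call $x$ *special* at a point $\zeta$ of the tower if $\zeta(1+x)=\zeta$. Comparing reduced traces shows that $x$ is special at $[z,g]$ exactly when $gxg^{-1}$ lies in $B_j$ and is orthogonal to the negative plane $z$. In particular $E\subset B_j$, and the trace zero part of $B_j$ is $F\mathbf i\oplus e_jE\mathbf j$. This defines $e_j$.

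For a $K$-invariant Schwartz function $\Phi$ on $\mathbb V$, set
$$Z_t(\Phi)=\sum_{\zeta\in X_K}\ \sum_{\substack{x\text{ special at }\zeta\\ Q(x)=t}}\Phi(x)\,[\zeta].$$
This divisor is defined over $F$, and it is Kudla's weighted special divisor [K1] in each of the $d$ uniformizations. If $\Phi(0)=0$, then $\sum_t Z_t(\Phi)q^t$ is a Hilbert modular form of weight $3/2$ with values in $\mathrm{Pic}(X_K)\otimes\mathbb C$ [YZZ1].

Let $D=\int\chi(h)^{-1}[Ph]\,dh$. The geometric components of $X_K$ form a torsor under a group of exponent two. Since $\chi^2\neq1$, the divisor $D$ has degree zero on each of them.

### 3.2. The cocycle

Take $\varphi'_a$ as in Lemma 2 for the line $F\mathbf i$. Put $\Phi_a=\varphi_a'\otimes\varphi$ and $s_a=\vartheta_a^2$. Since $\varphi(0)=0$, every $Z_t(\Phi_a)$ is disjoint from $D$. By modularity we can write
$$\vartheta_a\sum_tZ_t(\Phi_a)q^t=\sum_iC_{a,i}\,f_i+\sum_t\operatorname{div}(\Psi_{a,t})\,q^t. \tag{1}$$
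Here the $f_i$ are rational modular forms of weight $2$, the $C_{a,i}$ are $\mathbb Q$-divisors over $F$ disjoint from $D$, and $\Psi_{a,t}\in F(X_K)^\times\otimes\mathbb Q$. None of these depends on $j$ or on the conjugate of $\chi$. Define an equivariant formal series with coefficients in $M(\chi)$ by
$$m_a=\sum_t\Psi_{a,t}(D)\,q^t .$$

Fix $j$. Normalize $dd^c$ by $dd^c\log|z|=\delta_0$, and choose a function $g$ on $X_K(\mathbb C)$ with $dd^cg=\delta_D$. Then $g(\operatorname{div}\Psi)=\log_j\Psi(D)$.

Let $G_a(\tau)$ be the integral of $g$ against the Kudla–Millson theta form of $\Phi_a$. It is smooth, slowly increasing and modular of weight $3/2$.

Let $-R(x,z)$ be the value of $Q$ on the projection of $x$ to the plane $z$, and put $E_1(r)=\int_r^\infty e^{-u}\,du/u$. By Kudla's Green equation [K2, §11], the term of the theta form indexed by $x\neq0$ is the current
$$\Big(dd^c\,\tfrac12E_1\big(4\pi v_jR(x,z)\big)+\delta_{x^\perp}\Big)q^{Q(x)} .$$
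At the points of $D$, the function $R$ depends only on the component of $x$ in $e_jE\mathbf j$. This gives the see-saw factorization
$$G_a=\sum_tg\big(Z_t(\Phi_a)\big)q^t+\vartheta_a\,\Xi,$$
where
$$\Xi=\frac12\int\chi(h)^{-1}\sum_{w\in e_jE}\varphi(w\bar h/h)\,E_1\big(4\pi v_j|Q(w)_j|\big)\,q^{Q(w)}\,dh .$$
The function $\Xi$ does not depend on $a$, and $\bar\partial\Xi=-\frac12\theta_j(\varphi)$. By (1), the weight two form
$$G'_a:=\vartheta_aG_a-\sum_ig(C_{a,i})f_i$$
equals $\log_jm_a+s_a\Xi$.

Thus $G'_a/s_a$ is a primitive of $-\frac12\theta_j(\varphi)$ on $\{s_a\ne0\}\subset\overline Y$, and
$$s_bG'_a-s_aG'_b=\log_j(s_bm_a-s_am_b)$$
is a holomorphic modular form of weight $3$.

Modular forms are cut out among formal series by $\mathbb Q$-linear relations. By Lemma 1, $s_bm_a-s_am_b$ is therefore a modular form with coefficients in $M(\chi)$. The Čech cocycle $(s_bm_a-s_am_b)/s_as_b$, multiplied by a universal factor $\pm2$, defines an equivariant class
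$$c\in\mathsf H^1_{\overline{\mathbb Q}}\otimes M(\chi)\qquad\text{with}\qquad \log_jc=\theta_j(\varphi)\ \text{ for all }j .$$
It remains to show that the coefficients of $c$ are units.

### 3.3. Valuations

Fix a prime $\mathfrak p$ of $F$. Let $M_{\mathfrak p}\subset M(\chi)$ be the common kernel of the valuations above $\mathfrak p$. The next lemma uses degenerate Schwartz functions, in the spirit of [YZZ2].

**Lemma 4.** *Suppose $\mathbb B_{\mathfrak p}$ is split. Suppose also that for every $x$ in the support of any $\Phi_a$, the element $x_{\mathfrak p}$ generates a quadratic field and does not lie in $E_{\mathfrak p}$. Then $c\in\mathsf H^1_{\overline{\mathbb Q}}\otimes M_{\mathfrak p}$.*

*Proof.* Fix an embedding $\overline F\to\mathbb C_p$ above $\mathfrak p$. Néron's local pairing gives a locally constant function $g_p$ on $X_K(\mathbb C_p)\setminus|D|$ with $g_p(\operatorname{div}\Psi)=\operatorname{ord}\Psi(D)$.

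We claim that $\sum_tg_p(Z_t(\Phi_a))q^t$ is a holomorphic modular form of weight $3/2$. Granting this, (1) shows that $\operatorname{ord}m_a$ is modular of weight $2$. Then the cocycle defining $\operatorname{ord}c$ is the coboundary of $(\operatorname{ord}m_a/s_a)_a$, which proves the lemma.

To prove the claim, we may take $\Phi=\Phi_{\mathfrak p}\otimes\Phi^{\mathfrak p}$ and $K=K_{\mathfrak p}K^{\mathfrak p}$. Since $x_{\mathfrak p}$ generates a field, $Z_t(\Phi)$ lies in the supersingular locus. By Carayol [Ca], this locus is, compatibly with the action of $G$,
$$B'^\times\backslash\big(\mathcal M/K_{\mathfrak p}\times G^{\mathfrak p}/K^{\mathfrak p}\big).$$
Here $B'$ is the totally definite quaternion algebra that is ramified at $\mathfrak p$ and agrees with $\mathbb B$ at the other primes. The space $\mathcal M$ is the Lubin–Tate tower modulo $F_{\mathfrak p}^\times$. It classifies lifts, up to isogeny, of the formal $\mathcal O_{\mathfrak p}$-module of height two, with a basis of the rational Tate module. The group $B_{\mathfrak p}'^\times$ acts continuously on $\mathcal M/K_{\mathfrak p}$.

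Let $V'$ be the trace zero part of $B'$, with the form $\rho\,\mathrm{Nrd}$. If $y\in V'_{\mathfrak p}$ lifts to a quasi-endomorphism of $m\in\mathcal M$, let $x(y,m)\in\mathbb V_{\mathfrak p}$ be its action on the Tate module. Comparing traces as before, the special elements at $[m,g]$ are the elements $(x(y,m),g^{-1}yg)$, for those $y\in V'$ that lift to $m$. For small $K^{\mathfrak p}$ we obtain
$$g_p(Z_t(\Phi))=\sum_{g\in B'^\times\backslash G^{\mathfrak p}/K^{\mathfrak p}}\ \sum_{\substack{y\in V'\\Q(y)=t}}\Phi^{\mathfrak p}(g^{-1}yg)\,\mu_g(y),$$
where
$$\mu_g(y)=\sum_{\substack{m\in\mathcal M/K_{\mathfrak p}\\ y\text{ lifts to }m}}\Phi_{\mathfrak p}(x(y,m))\,g_p([m,g]).$$
It suffices to show that $\mu_g$ is a Schwartz function on $V'_{\mathfrak p}$, since our series is then a finite sum of ternary theta series.

*The sum is finite.* By the uniqueness of canonical lifts [Gr], the points to which $y\neq0$ lifts form at most two $G_{\mathfrak p}$-orbits. The stabilizer of such a point $m$ is the centralizer of $x(y,m)$. So $m\mapsto x(y,m)$ has finite fibres, and its image meets $\operatorname{supp}\Phi_{\mathfrak p}$ in finitely many $K_{\mathfrak p}$-orbits.

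*No point in the sum lies in $|D|$.* Otherwise its formal module would have two noncommuting quasi-endomorphisms, because $\operatorname{supp}\Phi_{\mathfrak p}$ is $K_{\mathfrak p}$-stable and avoids $E_{\mathfrak p}$. But in characteristic zero the endomorphisms act faithfully on the one-dimensional Lie algebra.

*The support is compact and avoids $0$.* The space $V'_{\mathfrak p}$ is anisotropic, and $Q(y)$ must lie in the compact set $Q(\operatorname{supp}\Phi_{\mathfrak p})\subset F_{\mathfrak p}^\times$.

*The function is locally constant.* Scaling $y$ by a number near $1$ changes no term. Conjugating $y$ by $\gamma$ near $1$ replaces each of the finitely many $m$ by $\gamma m$, which changes no term either. These two operations fill a neighbourhood of $y$. ∎

*End of the proof of Theorem 3.* Let $\mathcal S$ be the space of $\overline{\mathbb Q}$-valued Schwartz functions on $\mathbb A_E$, and put
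$$\mathcal S'=\{\varphi\in\mathcal S:\ \theta_1(\varphi)\in\mathsf H^1_{\overline{\mathbb Q}}\otimes\log_1M_{\mathfrak p}\}.$$
This definition does not involve $\rho$ or the choice of $e_1$. The subspace $\mathcal S'$ is stable under the Weil representation of $\mathrm{SL}_2(F)$, hence by density under $\mathrm{SL}_2(\mathbb A)$.

Let $w\in E_{\mathfrak p}^\times$. The norms from $E_{\mathfrak p}$ have index at most $2$ in $F_{\mathfrak p}^\times$, while the squares have index at least $4$. So we can choose $\rho$ such that $(w\mathbf j)^2=-Q(w)/\rho$ is a norm and not a square at $\mathfrak p$. Then $\mathbb B_{\mathfrak p}$ is split and $w\mathbf j$ generates a field.

Take $\Omega$ small in Lemma 2. By Lemma 4, $\mathcal S'$ contains every $\varphi$ supported close enough to $w$ at $\mathfrak p$. By a partition of unity, it contains every $\varphi$ supported where $Q_{\mathfrak p}\ne0$.

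Consequently the upper unipotent subgroup of $\mathrm{SL}_2(F_{\mathfrak p})$ acts trivially on $\mathcal S/\mathcal S'$. So does its normal closure, which is $\mathrm{SL}_2(F_{\mathfrak p})$. But $\ker\theta_1\subset\mathcal S'$, and $\mathsf S^1$ is semisimple with no $\mathrm{SL}_2(F_{\mathfrak p})$-invariants, by strong approximation. Hence $\mathcal S'=\mathcal S$.

By Lemma 1, the class $c$ of §3.2 has coefficients in $\bigcap_{\mathfrak p}M_{\mathfrak p}=U(\chi)$. ∎

## 4. Rationality of a Shimizu kernel

Let $V=M_2(F)\oplus F^{n-2}$, with $Q=\det+\text{(sum of squares)}$ and $n\equiv2\pmod 4$. Put $(x,y)=Q(x+y)-Q(x)-Q(y)$. The signature is $(n,2)$ at every real place.

At each real place take a component of
$$\{[Z]:(Z,Z)=0,\ (Z,\bar Z)<0\}.$$
Let $X$ be the quotient of the product of these domains by a deep principal congruence subgroup of $\mathrm{Spin}(V)$. Let $\mathcal L$ be the line bundle whose sections are the functions homogeneous of degree $-1$ in each $Z_j$.

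We use the canonical model for the subgroup of $\mathrm{Res}_{F/\mathbb Q}\mathrm{GSpin}(V)$ with rational spinor norm. Its reflex field is $\mathbb Q$. The level is generated by the principal congruence subgroup and the elements $(\delta_u,\delta_u)\in\mathrm{GSpin}(M_2)$, which act on $M_2$ by conjugation. Then $X$ is geometrically connected over $\mathbb Q$.

For $n=2$ we have $X=Y\times Y$ over $\mathbb Q$, and $\mathcal L=\omega\boxtimes\omega$. Invertible functions on $X$ are constant, so the two $\mathbb Q$-structures on this bundle differ by a scalar. Modulo $\mathbb Q^\times$, the scalar does not depend on the level.

At one real place put $R=|(x,Z)|^2/|(Z,\bar Z)|$ and
$$\xi(x)=e(Q(x)\tau)\,\frac{e^{-4\pi vR}}{(x,Z)},\qquad \kappa(x)=\bar\partial\Big(\xi(x)-\frac{e(Q(x)\tau)}{(x,Z)}\Big), \tag{2}$$
where $\bar\partial$ acts on both $\tau$ and $Z$. The form $\kappa(x)$, a variant of the Kudla–Millson form, is smooth and $\bar\partial$-closed. Explicitly,
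$$\kappa(x)=-4\pi\, e(Q(x)\tau)\,e^{-4\pi vR}\ \bar\partial\Big(\frac{v\,(x,\bar Z)}{|(Z,\bar Z)|}\Big).$$

The $d\bar\tau$-coefficient is the Siegel Gaussian times a linear form on the negative plane. The other coefficients are $v$ times the Gaussian times linear forms on the positive part. By the transformation law of Siegel theta series (cf. [Bo, Theorem 4.1]),
$$\Theta_V(\Phi)=\sum_{x\in V}\Phi(x)\,\kappa(x_1)\wedge\dots\wedge\kappa(x_d)$$
is a slowly increasing closed $(0,d)$-form on $Y\times X$ with values in $\omega^{n/2}\boxtimes\mathcal L$.

Call a Schwartz function $\Phi$ *rational* if it is rational-valued and invariant under conjugation by the $\delta_u$.

**Lemma 5.** *If $n\ge6$, then $H^i(\overline X,\mathcal L)=0$ for $i<d$.*

*Proof.* Represent a class by a smooth $(0,i)$-form $\alpha$ on $\overline X$. We first show that $\alpha$ is square integrable for the invariant metrics.

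The space $V$ has Witt index two. So a Siegel set is described, up to a compact factor, by two parameters $y_1\gtrsim y_2\gtrsim1$. These are the sizes of the imaginary parts of the two tube domain coordinates coming from $M_2$, and they are the same at all real places.

A Siegel set has relatively compact image in the toric chart at its cusp [AMRT, Ch. III]. So $\alpha$ has bounded coefficients with respect to the constant differentials on the tube domain and the standard frame of $\mathcal L$. The constant differentials have norm $O(y_1)$, and the frame has squared norm $\asymp(y_1y_2)^d$. The measure is $\asymp(y_1^{n-1}y_2)^{-d}\,d^\times y_1\,d^\times y_2$. Hence
$$\|\alpha\|^2\lesssim\int_{y_1\gtrsim y_2\gtrsim1}y_1^{2i-(n-2)d}\,d^\times y_1\,d^\times y_2<\infty .$$

Next, there is no nonzero $L^2$ harmonic $(0,i)$-form. The Laplacian is a sum of nonnegative partial Laplacians, one for each real place, and they preserve multidegrees. A harmonic component of total degree less than $d$ has degree zero at some place $j$, so it is holomorphic in $Z_j$. If it were nonzero, its coefficients would generate a unitary lowest weight module of $\mathfrak{so}(n,2)$ of scalar weight $1$. But the unitary scalar weights are $\{0\}\cup[n/2-1,\infty)$ [Wa].

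By completeness of the metric, $\alpha$ is therefore an $L^2$ limit of forms $\bar\partial\beta$ with $\beta$ compactly supported.

Let $\gamma$ be a smooth closed form on $\overline X$ of complementary degree, with values in $K_{\overline X}\otimes\mathcal L^{-1}$. Its coefficients in logarithmic frames vanish along $\partial$, and the invariant metrics grow logarithmically. So $\gamma$ is square integrable, and $\int\alpha\wedge\gamma=0$. By Serre duality, $[\alpha]=0$. ∎

**Lemma 6.** *If $n\geq6$ and $\Phi$ is rational, then the class of $\Theta_V(\Phi)$ is $\mathbb Q$-rational.*

*Proof.* By Lemma 5, the class lies in $H^0(\overline Y,\omega^{n/2})\otimes H^d(\overline X,\mathcal L)$. So it suffices to show that its Fourier coefficients are rational. The minimal boundary of $X$ has codimension $(n-1)d$, so by (F3) we may compute them on $X^{\rm an}$.

We have $\kappa(0)=0$. For $x\neq0$, apply (2) at one place after another, as an identity of currents. The sums of the resulting primitives converge locally because of the Gaussian factors. So the $t$-th coefficient is the class of
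$$(-1)^d\sum_{Q(x)=t,\ x\neq 0}\Phi(x)\bigwedge_j\bar\partial\frac1{(x_j,Z_j)} .$$

This current vanishes unless $t$ is totally positive. In that case it represents a Gysin class of Kudla's weighted special cycle [K1], which is defined over $\mathbb Q$. On the component $x^\perp$, one pushes forward the section of $\mathcal L\otimes\det(\text{normal bundle})$ given by the equations $(x_j,Z_j)=0$. This section comes from a $\mathbb Q$-rational invariant section on the compact dual of $x^\perp$. By (F2), the class is rational. ∎

**Theorem 7.** *Let $V_0=M_2(F)$ and let $\Phi$ be rational. Then*
$$[\Theta_{V_0}(\Phi)]\in H^d(\overline Y^3,\omega\boxtimes\omega\boxtimes\omega)$$
*is $\mathbb Q$-rational, up to a nonzero scalar depending only on $F$.*

*Proof.* Take $\varphi'_1,\dots,\varphi'_r$ as in Lemma 2 with $\beta=1$. For $T\subset\{1,\dots,r\}$ put
$$V_T=V_0\oplus\bigoplus_{a\in T}F^4,\qquad \Phi_T=\Phi\otimes\bigotimes_{a\in T}\varphi_a'^{\otimes4},\qquad s_T=\prod_{a\in T}\vartheta_a^4 .$$
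Let $X_T$ and $\Theta_T$ be the corresponding variety and theta form. Choose levels and compactifications so that there are compatible maps $\overline X_T\to\overline X_{T'}$ over $\mathbb Q$ for $T\subset T'$. The formula for $\kappa$ gives the see-saw identity, as an equality of forms:
$$\Theta_{T'}|_{Y\times X_T}=s_{T'\setminus T}\,\Theta_T . \tag{3}$$

Write $A^q$ for slowly increasing $(0,q)$-forms. Consider the double complex
$$C^{p,q}=\bigoplus_{\emptyset\ne T_0\subsetneq\dots\subsetneq T_p}A^q\big(Y\times X_{T_0},\ \omega^{1+2|T_p|}\boxtimes\mathcal L\big).$$
Its horizontal differential is the alternating sum of the face maps. The first face map is restriction from $X_{T_1}$ to $X_{T_0}$. The last is multiplication by $s_{T_p\setminus T_{p-1}}$. The others are identities.

By (F1) and GAGA, $C$ computes the coherent cohomology of a diagram of projective varieties and line bundles over $\mathbb Q$. So $H^*(C)$ and the spectral sequence
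$$E_1^{p,q}=\bigoplus H^q\big(\overline Y\times\overline X_{T_0},\ \omega^{1+2|T_p|}\boxtimes\mathcal L\big)\ \Longrightarrow\ H^{p+q}(C)$$
are defined over $\mathbb Q$. By Lemma 5 and the Künneth formula, $E_1^{p,q}=0$ for $q<d$. Hence the edge map $H^d(C)\to E_1^{0,d}$ is injective.

By (3), the family $(\Theta_T)_{T\neq\emptyset}\in C^{0,d}$ is a cocycle. Its image in $E_1^{0,d}$ is rational by Lemma 6. So its class in $H^d(C)$ is rational.

Define $C_\emptyset$ like $C$, with every $X_{T_0}$ replaced by $X_\emptyset$. Restriction $C\to C_\emptyset$ is rational on cohomology, and it sends our cocycle to $(s_T\Theta_\emptyset)_T$. This is the image of $\Theta_\emptyset$ under the augmentation
$$A^*(Y\times X_\emptyset,\ \omega\boxtimes\mathcal L)\to C_\emptyset,\qquad\beta\mapsto(s_T\beta)_T .$$

On the level of sheaves, the augmented complex is the barycentric subdivision of the Koszul complex of $\vartheta_1^4,\dots,\vartheta_r^4$. It is exact because these sections have no common zero. So the augmentation induces a $\mathbb Q$-rational isomorphism on cohomology, and $[\Theta_\emptyset]$ is rational. ∎

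## 5. The coproduct

### 5.1. Test vectors

By Tate's lifting theorem [Se, §6], there is a finite order Hecke character $\psi$ of $E$ with $\chi(h)=\psi(h/\bar h)$. From now on, equivariance refers to the Galois orbit of $\psi$.

Let $\pi$ be the automorphic induction of $\psi$ to $\mathrm{GL}_2$ over $F$. It is cuspidal of parallel weight one, with Hecke eigenvalues
$$\lambda(\mathfrak a)=\sum_{\mathrm{Nm}\,\mathfrak A=\mathfrak a}\psi(\mathfrak A),$$
the sum being over integral ideals of $E$.

Describe a vector in the finite part of $\pi$ by its normalized Kirillov function $a(x)=|x|^{-1/2}W(\mathrm{diag}(x,1))$ on $\mathbb A^\times$. The vector corresponds to a holomorphic function $f$ on $(\mathbb C\setminus\mathbb R)^d$, and
$$f(\tau^I)\,\eta_I=\alpha_I(a)\in\mathsf S^{|I|}.$$

Let $N_0$ be an integer divisible by $\mathfrak l$, by the discriminant of $E$ and by the conductor of $\psi$. Let $S$ be the set of primes of $F$ dividing $N_0$. For an idele $x$, write $x^S$ for its ideal away from $S$. Write $\mathcal O_S$ and $\mathcal O_{E,S}$ for the products of the local rings of integers above $S$. The functions
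$$a_k(x)=\lambda(x^S)\,\mathbf 1[x_S\in\varpi^k\mathcal O_S^\times]\qquad(0\le k\le d)$$
lie in the Kirillov model.

Choose a power $N$ of $N_0$ with two properties:

- $K_S=1+NM_2(\mathcal O_S)$ fixes all the $a_k$, for all conjugates of $\psi$;
- $1+N\mathcal O_S\subset\mathrm{Nm}(1+N_0\mathcal O_{E,S})$.

Put
$$b(t)=\lambda(t^S)\,\mathbf 1[t_S\in\varpi(1+N\mathcal O_S)].$$
Let $K_E=\{x\in1+N_0\mathcal O_{E,S}:\mathrm{Nm}\,x\in1+N\mathcal O_S\}$, and let $\varphi$ be the characteristic function of $K_E\times\widehat{\mathcal O}_E^S$. It is rational-valued and vanishes at $0$.

**Lemma 8.** *For any choice of $e_j$, we have $\theta_j(\varphi)=r\,\psi(e_j)^{-1}\alpha_{\{j\}}(b)$, with $r\in\mathbb Q^\times$ independent of the conjugate of $\psi$. This form is nonzero.*

*Proof.* Let $\operatorname{sgn}t=\{j\}$. If $t\notin Q(e_jE)$, then both $t$-th coefficients vanish, by the Hasse norm theorem. Otherwise, unfolding shows that the coefficient of $\theta_j(\varphi)$ is
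$$\psi(e_j)^{-1}\int_{x\in\mathbb A_E,\ Q(x)=t}\psi(x)\varphi(x)\,dx=r\,\psi(e_j)^{-1}b(t),$$
where $r$ is the volume of the norm one subgroup of $K_E\times\widehat{\mathcal O}_E^{S,\times}$.

Since $\chi(h/\bar h)=\chi(h)^2$ is not identically $1$, there is $u\in\mathbb A_E^1$ with $\chi(e_ju)\ne-1$. By Chebotarev's theorem there is $x\in e_juE^\times$ with $x_S\in K_E$ and with $x^S=\mathfrak P$ a split prime. Then $Q(x)$ has sign $\{j\}$, and
$$b(Q(x))=\psi(\mathfrak P)+\psi(\overline{\mathfrak P})=\psi(\overline{\mathfrak P})\big(1+\chi(e_ju)\big)\neq0 .\qquad∎$$

### 5.2. The action of the kernel

Let $\Phi$ be the characteristic function of the set of $x\in M_2(\mathbb A)$ whose adjugate lies in
$$\mathrm{diag}(\varpi,1)K_S\times M_2(\widehat{\mathcal O}_F^S).$$
It is rational in the sense of §4. Use coordinates $(\tau,z,w)$ on $Y^3$, normalized so that
$$(x,Z)=w(x_{21}z+x_{22})-(x_{11}z+x_{12}),\qquad |(Z,\bar Z)|=4\operatorname{Im}z\operatorname{Im}w .$$

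For $\beta\in\mathsf S^k$, take the component in $\mathsf H^1\otimes\mathsf H^{k-1}$ of
$$\int_{w\in Y}\Theta_{V_0}(\Phi)\wedge\beta(w)\wedge dw_1\wedge\dots\wedge dw_d .$$
Then apply a $\mathbb Q$-linear projection $\mathsf H^{k-1}\to\mathsf S^{k-1}$. This defines
$$\Delta_k:\mathsf S^k\to\mathsf H^1\otimes\mathsf S^{k-1}.$$
By Theorem 7 and Serre duality, $\Delta_k$ is $\mathbb Q$-rational up to a scalar depending only on $F$.

**Proposition 9.** *For $|J|=k\geq1$,*
$$\Delta_k\,\alpha_J(a_k)=r_k(2\pi i)^d\sum_{j\in J}(-1)^{\#\{i\in J\,:\,i<j\}}\ \alpha_{\{j\}}(b)\otimes\alpha_{J\setminus\{j\}}(a_{k-1}),$$
*where $r_k\in\mathbb Q^\times$ is independent of $J$ and of the conjugate of $\psi$.*

*Proof.* Let $f$ correspond to $a_k$, and let $t\ne0$. The $t$-th Fourier coefficient in $\tau$ unfolds to a finite sum, over $x\in\Gamma(N)\backslash\{\det x=t\}$, of integrals over $\mathbb H^d$. We evaluate these one variable at a time.

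Put $(f|x)(z)=f(xz)/(x_{21}z+x_{22})$. We claim that $\int_{\mathbb H}\kappa(x)\wedge\beta\wedge dw$ is given by the following table, up to a universal factor $\pm2\pi i$ in each entry.

| | $t>0$ | $t<0$ |
|---|---|---|
| $\beta=f(w)$ | $e(t\tau)\,(f\vert x)(z)$ | $0$ |
| $\beta=f(\bar w)\eta(w)$ | $e(t\tau)\,(f\vert x)(\bar z)\,\eta(z)$ | $e(t\bar\tau)\,\eta(\tau)\,(f\vert x)(z)$ |

By (2) and Stokes' theorem, the integral has two contributions. The first is the residue along $w=xz$. It occurs only for $t>0$ and gives the first column. The second is $\pm\bar\partial_{\tau,z}\int\xi(x)\,\beta\wedge dw$, which vanishes in the first row for reasons of degree.

For the second row, covariance under $\mathrm{SL}_2(\mathbb R)^2$ reduces the computation of $\int\xi(x)\,\beta\wedge dw$ to $z=i$ and $x=|t|^{1/2}\mathrm{diag}(\pm1,1)$. Use the disc coordinate $\zeta=(w-i)/(w+i)$.

If $t>0$, the integrand is a radial measure times $\zeta^{-1}$ times an antiholomorphic function. Its integral is $0$.

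If $t<0$, it is a radial measure times an antiholomorphic function. Here $R=|t|y$ with $y=(1-|\zeta|^2)^{-1}$, and the mean value property gives
$$2\pi i\,e(t\tau)\,(f|x)(z)\int_1^\infty e^{-4\pi|t|vy}\,\frac{dy}{y}.$$
Applying $\bar\partial$ gives the last entry of the table.

Each $\kappa(x_j)\wedge dw_j$ has even degree. So the local results are multiplied in the order of the places, up to a sign depending only on $d$ and $k$. The terms of degree one in $\tau$ are those with $\operatorname{sgn}t=\{j\}$ for some $j\in J$. Moving $\eta_j(\tau)$ to the front gives the sign in the statement.

It remains to compute $\sum_x\Phi(x)\,f|x$ for such $t$. Let $x^*$ be the adjugate of $x$. The central character of $\pi$ is totally odd, so
$$f|x=|\mathbf Nt|^{-1/2}\pi(x^{-1})f=-|\mathbf Nt|^{-1/2}\pi(x^*)f .$$
The sum is empty unless $t_S\in\varpi(1+N\mathcal O_S)$. In that case, strong approximation identifies $\sum\pi(x^*)$ with $\pi(\mathrm{diag}(\varpi,1))$ times the Hecke operator of the ideal $t^S$.

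The Hecke operator has eigenvalue $\mathbf N(t^S)^{1/2}\lambda(t^S)$. The operator $\pi(\mathrm{diag}(\varpi,1))$ sends $a_k$ to $|\varpi|^{1/2}a_{k-1}$. Since $|\mathbf Nt|=\mathbf N(t^S)/|\varpi|$, the sum corresponds to the vector $-|\varpi|\,b(t)\,a_{k-1}$.

So the two sides, as forms, have the same nonconstant Fourier coefficients in $\tau$. Their difference is invariant under $\Gamma$ and under all real translations in $\tau$. These generate $\mathrm{SL}_2(\mathbb R)^d$. The weight is odd, so the difference is zero. ∎

## 6. Proof of Theorem A

In this section a *constant* is a nonzero complex number whose class modulo $\mathbb Q^\times$ depends only on $E$. Put $[d]=\{1,\dots,d\}$.

**Lemma 10.** *Up to a constant, $\alpha_{[d]}(a_d)/L(1,\chi)\in\mathsf S^d$ is equivariant.*

*Proof.* This is the Rankin–Selberg argument of [Sh]. By Serre duality it suffices to pair with $\mathsf S^0$. That space is spanned by the forms $\alpha_\emptyset(a')$, where $a'$ is a Kirillov function of a cuspidal representation $\pi'$ of parallel weight one. The group $\mathrm{Aut}(\mathbb C)$ acts on these through the values of $a'$.

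Unfold against an Eisenstein series. The pairing, divided by the index of $\Gamma$, is a constant times
$$\operatorname*{Res}_{s=1}\ \frac1{[\mathcal O_F^\times:\Lambda]}\sum_{t\gg0\ \mathrm{mod}\ \Lambda}\frac{a'(t)\,a_d(-t)}{(\mathbf Nt)^s},$$
where $\Lambda$ is a sufficiently small group of totally positive units of finite index.

Detect the condition that $t$ is a totally positive element of $F$ by ray class characters $\nu$. The series becomes a rational multiple of a finite sum of integrals
$$\int_{\mathbb A^\times}a'(x)\,a_d(-x)\,\nu(x)\,|x|^s\,d^\times x .$$

Such an integral has a pole at $s=1$ only if $\pi'\otimes\nu\cong\pi^\vee$. This condition is preserved by $\mathrm{Aut}(\mathbb C)$. When it holds, the integral equals
$$\frac{\zeta_F(s)\,L(s,\varepsilon)\,L(s,\chi)}{\zeta_F(2s)}$$
times a rational function of finitely many variables $\mathbf N\mathfrak p^{-s}$. That rational function is regular at $s=1$, and its formation commutes with $\mathrm{Aut}(\mathbb C)$. Taking residues proves the lemma. ∎

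Apply $\Delta_d,\Delta_{d-1},\dots,\Delta_1$ in turn, each to the last tensor factor. By Proposition 9, $\alpha_{[d]}(a_d)$ is sent to a constant times
$$\mathcal A=\sum_{p\in\mathfrak S_d}\operatorname{sign}(p)\ \alpha_{\{p(1)\}}(b)\otimes\dots\otimes\alpha_{\{p(d)\}}(b)\otimes\alpha_\emptyset(a_0).$$
The maps $\Delta_k$ are rational up to constants. So by Lemma 10, $\mathcal A/L(1,\chi)$ is equivariant up to a constant.

Moreover $\mathcal A\ne0$. Indeed $a_0(1)=1$, and by Lemma 8 the $\alpha_{\{j\}}(b)$ are nonzero harmonic forms of distinct types, hence linearly independent.

Now apply Theorem 3 to the function $\varphi$ of §5.1. Write $c=\sum_ic_i\otimes u_i$, with equivariant $c_i\in\mathsf H^1_{\overline{\mathbb Q}}$. By Lemma 8,
$$\alpha_{\{j\}}(b)=r^{-1}\psi(e_j)\sum_i(\log_ju_i)\,c_i .$$
Substituting into $\mathcal A$ gives
$$\mathcal A=R(\chi)\cdot\Big[\,r^{-d}\prod_j\psi(e_j)\sum_{p\in\mathfrak S_d}\operatorname{sign}(p)\ c_{p(1)}\otimes\dots\otimes c_{p(d)}\otimes\alpha_\emptyset(a_0)\Big].$$
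The bracket is equivariant and nonzero. Hence $R(\chi)/L(1,\chi)$ is equivariant up to a constant.

The representation $\mathrm{Ind}_E^F\chi$ is real orthogonal, so its root number is $1$ [FQ]. Let $\mathfrak f$ be the conductor of $\chi$ and $D_E$ the discriminant of $E$. The functional equation reads
$$L^*(0,\chi)=(2\pi)^{-d}\sqrt{|D_E|\,\mathbf N\mathfrak f}\ L(1,\chi).$$
Since $\chi$ is trivial on the ideles of $F$, the ideal $\mathfrak f$ is stable under conjugation and has even exponent at each prime ramified over $F$. So $\mathbf N\mathfrak f$ is a square.

We conclude that there is $\gamma\in\mathbb C^\times$, depending only on $E$, such that
$$\gamma\,\frac{R(\chi)}{L^*(0,\chi)}$$
is equivariant for every ring class character with $\chi^2\ne1$.

It remains to see that $\gamma\in\mathbb Q$. The group $E^\times\mathbb A^\times\backslash\mathbb A_E^\times$ has quotients $\mathbb Z_2$ and $\mathbb Z_3$, so $E$ has ring class characters of orders $3$ and $4$. For these, $\mathrm{Ind}_E^F\chi$ has rational character, so Stark's conjecture holds [Ta, II.7.4]. Thus both $R(\chi)/L^*(0,\chi)$ and its product with $\gamma$ lie in $\mathbb Q(\chi)^\times$. Hence
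$$\gamma\in\mathbb Q(\sqrt{-3})\cap\mathbb Q(i)=\mathbb Q .$$
This proves Theorem A. ∎

## References

- [AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth compactifications of locally symmetric varieties*, 2nd ed., Cambridge, 2010.
- [Bo] R. Borcherds, Automorphic forms with singularities on Grassmannians, *Invent. Math.* 132 (1998).
- [Ca] H. Carayol, Sur la mauvaise réduction des courbes de Shimura, *Compositio Math.* 59 (1986); Sur les représentations $\ell$-adiques associées aux formes modulaires de Hilbert, *Ann. Sci. ÉNS* 19 (1986).
- [DL] W. Duke, Y. Li, Harmonic Maass forms of weight 1, *Duke Math. J.* 164 (2015).
- [Eh] S. Ehlen, CM values of regularized theta lifts and harmonic weak Maaß forms of weight 1, *Duke Math. J.* 166 (2017).
- [FQ] A. Fröhlich, J. Queyrut, On the functional equation of the Artin $L$-function for characters of real representations, *Invent. Math.* 20 (1973).
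- [Gr] B. Gross, On canonical and quasi-canonical liftings, *Invent. Math.* 84 (1986).
- [Ha] M. Harris, Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes, *J. Differential Geom.* 32 (1990).
- [Ho] A. Horawa, Motivic action on coherent cohomology of Hilbert modular varieties, arXiv:2009.14400.
- [K1] S. Kudla, Algebraic cycles on Shimura varieties of orthogonal type, *Duke Math. J.* 86 (1997).
- [K2] S. Kudla, Central derivatives of Eisenstein series and height pairings, *Ann. of Math.* 146 (1997).
- [La] K.-W. Lan, Vanishing theorems for coherent automorphic cohomology, *Res. Math. Sci.* 3 (2016).
- [Li] Y. Li, Algebraicity of higher Green functions at a CM point, arXiv:2106.13653.
- [Mi] J. Milne, Canonical models of (mixed) Shimura varieties and automorphic vector bundles, in *Automorphic forms, Shimura varieties, and $L$-functions* I, 1990.
- [Pi] R. Pink, *Arithmetical compactification of mixed Shimura varieties*, Bonner Math. Schriften 209, 1990.
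- [RW] D. Radchenko, C. Wheeler, Real quadratic fields and finite quantum dilogarithms I, arXiv:2609.21892.
- [Se] J.-P. Serre, Modular forms of weight one and Galois representations, in *Algebraic number fields*, Academic Press, 1977.
- [Sh] G. Shimura, The special values of the zeta functions associated with Hilbert modular forms, *Duke Math. J.* 45 (1978).
- [St] H. Stark, $L$-functions at $s=1$, II and IV, *Adv. Math.* 17 (1975) and 35 (1980).
- [Ta] J. Tate, *Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$*, Birkhäuser, 1984.
- [V1] M. Viazovska, CM values of higher Green's functions, arXiv preprint, 2011.
- [V2] M. Viazovska, Petersson inner products of weight one modular forms, arXiv:1211.4715.
- [Wa] N. Wallach, The analytic continuation of the discrete series I, II, *Trans. Amer. Math. Soc.* 251 (1979).
- [YZZ1] X. Yuan, S.-W. Zhang, W. Zhang, The Gross–Kohnen–Zagier theorem over totally real fields, *Compositio Math.* 145 (2009).
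- [YZZ2] X. Yuan, S.-W. Zhang, W. Zhang, *The Gross–Zagier formula on Shimura curves*, Ann. of Math. Studies 184, 2013.
- [Zh] R. Zhang, Stark units and cyclotomic Iwasawa theory over complex cubic fields, arXiv:2611.33349.
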